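# A Tokuyama formula for every root system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We write the spherical Whittaker function of a split $p$-adic group of any type, on a metaplectic cover of any degree, as a sum over the crystal $B(\lambda+\rho)$ with explicit local weights. The result also covers unramified quasi-split groups. In types $A$, $D$, $E_6$ and $E_7$ each weight is a closed product over the positive roots. We prove the type $B$ crystal conjecture of Brubaker, Bump, Chinta and Gunnells. We also settle the type $D$ conjecture of Chinta and Gunnells. It holds as stated in rank at most 4, fails as stated in rank 5, and holds in every rank after one correction to its definition of strictness.

## 1. Introduction

In type $A$, Tokuyama [T] wrote
$$x^\rho\prod_{\alpha>0}(1-tx^{-\alpha})\,\chi_\lambda(x)=\sum_{b\in B(\lambda+\rho)}G(b)\,x^{\operatorname{wt}b},$$
where each $G(b)$ is a product of local factors. By the Casselman–Shalika formula, the left side is a spherical Whittaker function. Inserting Gauss sums into $G(b)$ gives the Whittaker function on an $n$-fold cover, which is also the $p$-part of a Weyl group multiple Dirichlet series. Extending this to other root systems is a long-standing problem, surveyed in [Pu2].

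**Previous results.** Types refer to the crystal, that is, to the dual group.

- Type $A$ is known for all $n$ [BBF, M1, Pu1].
- Type $C$ is due to Hamel and King [HK] for $n=1$. Friedberg and Zhang [FZ1] treated all $n$, proving a conjecture of [BeBF] for odd $n$.
- In type $B$, a formula for $n=1$ is in [FZ2]. A crystal formula for even covers was conjectured in [BBCG]. A lattice-model version for $n=2$ is proved in [MSW].
- In type $D$, Chinta and Gunnells [CG2] conjectured a formula in 2009.
- In type $G_2$ with $n=1$, the conjecture of [FGG] was proved in [DF]. See also [Le].
- In general type, McNamara [M1] gives a sum of unevaluated integrals over the infinite crystal. Generic terms for cominuscule parabolics are evaluated in [BF], and the stable range of large $n$ is treated in [Ca]. Alcove-walk formulas (see [LS]) are uniform in type but are not indexed by $B(\lambda+\rho)$.

I know of no earlier proof of such a formula in types $D$, $E_6$, $E_7$, $E_8$ or $F_4$, even for $n=1$.

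**New results.** We start from the Demazure–Whittaker operators of Frechette, Friedberg and Gustafsson [FFG] and their metaplectic counterparts [CGP, PP].

1. Theorem 1 is a branching rule to any standard Levi subgroup, as a sum over paths in the dominant chamber.
2. Theorem 2 is a crystal formula for every root system.
3. Theorem 3 gives the weights as closed products in types $A$, $D$, $E_6$ and $E_7$. Proposition 6.1 gives all local factors in closed form for types $B$ and $C$, including the quasi-split classical groups.
4. Theorems 4 and 5 and Proposition 6.3 settle the conjectures of [BBCG] and [CG2].

In types $E_8$, $F_4$ and $G_2$ the local factors come from a finite recursion independent of $\lambda$. I do not obtain closed products for them.

**Method.** We truncate the operators at a real parameter and follow their jumps as the parameter goes from $0$ to $\infty$. Similar truncations appear in [SSV]. Weighting folded paths by local factors goes back to work on spherical Hecke algebras [KM, GL].

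## 2. Setting

Let $\Phi$ be a reduced root system in a Euclidean space, which it need not span. Let $\alpha_i$ ($i\in I$) be the simple roots and $W$ the Weyl group. For a vector $\mu$, write $\mu_i=\langle\mu,\alpha_i^\vee\rangle$. Let $\Lambda\supset\Phi$ be a lattice, and let $X$ be a coset of $\Lambda$ on which all $\mu_i$ are integers. Let $\mathbb C[X]$ be the span of the monomials $x^\mu$, $\mu\in X$.

Suppose we are given numbers $t_\alpha\ne0,-1$ and functions $g_\alpha,h_\alpha:\mathbb Z\to\mathbb C$, depending only on the orbit $W\alpha$. Extend $h_\alpha$ by zero to $\mathbb R$, and write $t_i,g_i,h_i$ when $\alpha=\alpha_i$. For $c\in\mathbb R$ define
$$T_i(c)\,x^\mu=g_i(\mu_i)\,x^{s_i\mu}+\Big(\sum_{a>c}-\sum_{a\ge\mu_i}\Big)h_i(a)\,x^{\mu-a\alpha_i},\qquad T_i=T_i(0).\tag{2.1}$$
All but finitely many terms cancel. We assume the following.

- **(W1)** $g_\alpha(0)=-t_\alpha$ and $h_\alpha(0)=1-t_\alpha$.
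- **(W2)** There is a $W$-stable sublattice $\Lambda_0\subset\Lambda$ such that $g_\alpha$ and $h_\alpha$ are periodic under $\langle\Lambda_0,\alpha^\vee\rangle$, and $h_\alpha(a)=0$ unless $a\alpha\in\Lambda_0$.
- **(W3)** The $T_i$ satisfy the braid relations and $(T_i+1)(T_i-t_i)=0$.

These conditions pass to Levi subsystems. For $J\subset I$ put
$$E_J=\sum_{w\in W_J}T_w,\qquad \mathcal W_J(\theta)=E_J\,x^\theta .$$

**Example A (covers).** Take an $n$-fold cover of a split group, with quadratic form $Q$ and residue cardinality $q\equiv1\pmod{2n}$. Let $\Phi$ be the coroots, $\Lambda$ the cocharacter lattice, and $X=\Lambda+\rho$. Put $n_\alpha=n/\gcd(n,Q(\alpha))$, and let $\Lambda_0$ be spanned by the $n_\alpha\alpha$. Set
$$t=q^{-1},\qquad g_\alpha(a)=t\,\mathbf g_{Q(\alpha)a},\qquad h_\alpha(a)=\begin{cases}1-t&n_\alpha\mid a,\\0&\text{otherwise,}\end{cases}$$
where the $\mathbf g_k$ are the $n$th order Gauss sums, with $\mathbf g_0=-1$.

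Then $x^{-\rho}T_ix^\rho$ is the operator of [PP, §4], and (W3) is proved in [CGP, §3]. By [CGP, M2, PP], $x^{-\rho}\mathcal W_I(\lambda+\rho)$ is the spherical Whittaker function at $\varpi^\lambda$, up to a power of $q$. By [CGP, Theorems 3 and 4], $x^{-\theta}\mathcal W_I(\theta)$ is the $p$-part constructed by averaging in [CG1], in the variables $x_i=tx^{-\alpha_i}$.

**Example B (quasi-split groups).** In the notation of [FFG], take $\Phi=\{\alpha^\vee/d_\alpha:\alpha\in\Sigma^{\rm nd}\}$ and $\Lambda_0=\Lambda$. Take $X=\Lambda+\rho$, where $\rho=\frac12\sum_{\alpha\in\Sigma^{\rm nd}_+}\alpha^\vee$. For the root $\alpha^\vee/d_\alpha$ set $t=(q_\alpha q_{\alpha/2})^{-1}$, $g=-t$ and $h=1-t$, except that
$$h(a)=q_{\alpha/2}^{-1/2}(1-q_\alpha^{-1})\quad\text{if } d_\alpha=2\text{ and }a\text{ is odd}.$$
Summing the geometric series in (2.1) shows that $x^{-\rho}T_ix^\rho$ is the Demazure–Whittaker operator of [FFG, §4]. That paper proves (W3) and shows that $x^{-\rho}\mathcal W_I(\lambda+\rho)$ is the spherical Whittaker function.

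## 3. The branching rule

### Statement

Fix a dominant integral weight $\omega$, and let $M=\{i:\omega_i=0\}$. For $\gamma\in W\omega$, let $u_\gamma$ be the shortest element of $W$ with $u_\gamma\gamma=\omega$. Write $\gamma\preceq\delta$ if $u_\gamma\ge u_\delta$ in Bruhat order, so that $\omega$ is the largest weight. We use Deodhar's lemma in the following form.

- If $\gamma_i>0$, then $u_{s_i\gamma}=u_\gamma s_i>u_\gamma$.
- If $\gamma_i=0$, then $u_\gamma\alpha_i=\alpha_j$ for some $j\in M$, and $u_\gamma s_i=s_ju_\gamma>u_\gamma$.

For $\tau>0$, define operators $L_i$, acting on the right on the space with basis $[\delta]$, $\delta\in W\omega$, by
$$[\delta]L_i=\begin{cases}[s_i\delta]+h_i(\tau\delta_i)[\delta]&\delta_i>0,\\ [\delta]&\delta_i=0,\\ t_i[s_i\delta]&\delta_i<0.\end{cases}\tag{3.1}$$
Fix any reduced word $u_\gamma=s_{i_1}\cdots s_{i_l}$, and define $R_\tau$ by
$$[\omega]L_{i_1}\cdots L_{i_l}=\sum_\delta R_\tau(\gamma,\delta)[\delta].$$
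By the subword property, $R_\tau(\gamma,\delta)=0$ unless $\gamma\preceq\delta$, and $R_\tau(\gamma,\gamma)=1$. When every $h_i(\tau\delta_i)$ equals $1-t_i$, these are the parabolic $R$-polynomials of [De], up to normalization.

A **path from $\theta\in X$** is a continuous piecewise linear map $\pi$ on $[0,\infty)$ such that:

- $\pi(0)=\theta$;
- the successive velocities form a chain $\gamma^1\prec\dots\prec\gamma^l=\omega$;
- $\pi(\tau)-\tau\pi'(\tau)\in X$ on each linear piece.

Put $\nu(\pi)=\pi(\tau)-\tau\omega$ for large $\tau$. The path is **dominant** if it stays in the closed dominant chamber. It is **strict** if, in addition, it meets the walls at only finitely many times.

Consider a bend $\gamma\to\delta$ of a strict path at time $\tau$, and let $J=\{i:\pi(\tau)_i=0\}$. Then $\gamma_i<0<\delta_i$ for all $i\in J$. The weight of the bend is
$$V_\tau(\gamma,\delta;J)=\sum_{u\in W_J}R_\tau(\gamma,u\delta)\prod_{\beta>0,\ u\beta<0}(g_\beta-h_\beta)\big(\tau\langle\delta,\beta^\vee\rangle\big).\tag{3.2}$$
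The arguments in the product are integers. Let $V(\pi)$ be the product of the weights of all bends of $\pi$.

The factor (3.2) does not depend on $\theta$. For a simple bend $\gamma=s_i\delta$, it is $h_i(\tau\delta_i)$ off the walls and $g_i(\tau\delta_i)$ on wall $i$. This is the familiar rule in type $A$.

**Theorem 1.** *For strictly dominant $\theta\in X$,*
$$\mathcal W_I(\theta)=\sum_\pi V(\pi)\,\mathcal W_M(\nu(\pi)),$$
*where $\pi$ runs over the finitely many strict paths from $\theta$. Each $\nu(\pi)$ is strictly dominant for $M$.*

### Proof

Write $c^-$ for a limit from the left.

**Lemma 3.1.**

(a) $T_i(c^-)=T_i(c)+h_i(c)x^{-c\alpha_i}$.

(b) $x^\eta T_i(c)=T_i(c-\eta_i)\,x^{s_i\eta}$ for $\eta\in\Lambda_0$.

(c) $T_i(c)\,T_i((-c)^-)=t_i$.

(d) For a word $\mathbf i=(i_1,\dots,i_l)$ and a vector $\xi$, put $w_k=s_{i_1}\cdots s_{i_k}$ and $c_k=\langle\xi,w_{k-1}\alpha_{i_k}^\vee\rangle$. Put $T_{\mathbf i}(\xi)=T_{i_1}(c_1)\cdots T_{i_l}(c_l)$. If $\mathbf i$ is reduced, this operator depends only on $w=w_l$ and $\xi$. We denote it by $T_w(\xi)$.

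*Proof.* Part (a) is immediate. For (b), apply both sides to $x^\mu$, shift the summation index by $\eta_i$, and use periodicity.

We prove (c) and (d) together. The operator $T_i(c)$ is right-continuous and jumps only at integers. After adding a small strictly dominant vector to $\xi$, we may therefore assume that no $\langle\xi,\beta^\vee\rangle$ is an integer. Part (c) then says that $T_{(i,i)}(\xi)=t_i$.

By (b), $x^\eta T_{\mathbf i}(\xi)=T_{\mathbf i}(\xi-\eta)x^{w^{-1}\eta}$ for $\eta\in\Lambda_0$. So we may assume that no point of $\Lambda_0$ is closer to $\xi$ than $0$ is. If $a$ lies strictly between $0$ and $\langle\xi,\beta^\vee\rangle$, then $a\beta$ is closer to $\xi$ than $0$ is, so $h_\beta(a)=0$ by (W2). Hence the $k$th factor is $T_{i_k}$ if $c_k>0$, and is $T_{i_k}(0^-)=t_{i_k}T_{i_k}^{-1}$ if $c_k<0$. This proves (c).

Choose $u\in W$ with $u\xi$ dominant. Then $c_k>0$ exactly when $uw_k>uw_{k-1}$. Thus
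$$T_{\mathbf i}(\xi)=T_u^{-1}T_{uw}\prod_{c_k<0}t_{i_k}.$$
For a reduced word, the set of roots $w_{k-1}\alpha_{i_k}$ depends only on $w$, and hence so does the scalar. ∎

For $\tau\ge0$ put $D_\gamma(\tau)=E_M\,T_{u_\gamma}(\tau\omega)$. For $j\in M$ we have $E_MT_j=t_jE_M$ and $s_j\omega=\omega$. So Lemma 3.1(d) and Deodhar's lemma give
$$D_\gamma(\tau)\,T_i(\tau\gamma_i)=\begin{cases}D_{s_i\gamma}(\tau)&\gamma_i>0,\\ t_iD_\gamma(\tau)&\gamma_i=0.\end{cases}\tag{3.3}$$

**Lemma 3.2.** For $\tau>0$,
$$D_\gamma(\tau^-)=\sum_\delta R_\tau(\gamma,\delta)\,D_\delta(\tau)\,x^{\tau(\gamma-\delta)},$$
and $\tau(\gamma-\delta)\in\Lambda_0$ whenever $R_\tau(\gamma,\delta)\neq0$.

*Proof.* We use induction along the chosen word. The case $\gamma=\omega$ is trivial. Assume the identity for $\gamma$, let $\gamma_i>0$, and multiply on the right by $T_i((\tau\gamma_i)^-)$. The left side becomes $D_{s_i\gamma}(\tau^-)$. By Lemma 3.1(b), the operator in the term indexed by $\delta$ becomes
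$$D_\delta(\tau)\,T_i((\tau\delta_i)^-)\,x^{\tau(s_i\gamma-s_i\delta)}.$$
By (3.3) and Lemma 3.1(a),(c),
$$D_\delta(\tau)\,T_i((\tau\delta_i)^-)=\begin{cases}D_{s_i\delta}(\tau)+h_i(\tau\delta_i)D_\delta(\tau)x^{-\tau\delta_i\alpha_i}&\delta_i>0,\\ D_\delta(\tau)&\delta_i=0,\\ t_iD_{s_i\delta}(\tau)&\delta_i<0.\end{cases}$$
Since $s_i\delta+\delta_i\alpha_i=\delta$, this is the rule (3.1). The exponents stay in $\Lambda_0$ by (W2). ∎

*Proof of Theorem 1.* When $\mu=y-\tau\delta$ lies in $X$, put $Z_\tau(y,\delta)=D_\delta(\tau)x^\mu$. We regard this as a particle at position $y$ with velocity $\delta$ at time $\tau$.

By (2.1), $T_i(\mu_i)x^\mu=(g_i-h_i)(\mu_i)x^{s_i\mu}$. Suppose $y_i=0$, so that $\mu_i=-\tau\delta_i$. Then (3.3) has two consequences.

- If $\delta_i<0$, then $Z_\tau(y,\delta)=(g_i-h_i)(-\tau\delta_i)\,Z_\tau(y,s_i\delta)$.
- If $\delta_i=0$, then $t_iZ_\tau(y,\delta)=D_\delta(\tau)T_ix^\mu=-Z_\tau(y,\delta)$, so $Z_\tau(y,\delta)=0$.

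Now let $y$ be dominant, with $J=\{i:y_i=0\}$ and $y-\tau\gamma\in X$. Apply Lemma 3.2 to $x^{y-\tau\gamma}$. Use the first rule to make each velocity dominant for $J$, and the second to discard those that are singular for $J$. This gives
$$D_\gamma(\tau^-)\,x^{y-\tau\gamma}=\sum_\delta V_\tau(\gamma,\delta;J)\,Z_\tau(y,\delta),\tag{3.4}$$
summed over $\delta\succeq\gamma$ with $y-\tau\delta\in X$ and $\delta_i>0$ for all $i\in J$.

Choose $K>0$ divisible by all nonzero integers of the form $\langle\gamma,\alpha^\vee\rangle$ or $\langle\gamma-\delta,\alpha^\vee\rangle$. Jumps of $D_\gamma$, bends of paths, and arrivals at walls all occur at times in $\frac1K\mathbb Z$. Start from
$$\mathcal W_I(\theta)=E_M\sum_\gamma T_{u_\gamma}x^\theta=\sum_\gamma Z_0(\theta,\gamma).$$
Between consecutive times in $\frac1K\mathbb Z$, a term is unchanged if its particle moves with its velocity, and the particle stays in the open chamber. At each such time apply (3.4). Since $V_\tau(\gamma,\gamma;\emptyset)=1$, the terms produced are the initial segments of strict paths, weighted by their bends.

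A velocity $\gamma\ne\omega$ has some $\gamma_i<0$, so it can be kept only for a bounded time. There are fewer than $|W\omega|$ bends. Hence there are finitely many strict paths, and eventually every term has velocity $\omega$. Such a term is $V(\pi)Z_\tau(\pi(\tau),\omega)=V(\pi)E_Mx^{\nu(\pi)}$. The last ray of $\pi$ lies in no wall, so $\nu(\pi)_i>0$ for $i\in M$. ∎

## 4. The crystal formula

Call a fundamental weight $\omega$ **small** if it is minuscule, or is the highest short root of a component of type $B_r$ ($r\geq2$), $E_8$, $F_4$ or $G_2$. Every nonempty root system has one. Let $\omega$ be small, and let $B(\theta)$ be the crystal of type $\Phi$ with highest weight $\theta$.

### Crystal elements as paths

We use two standard results.

1. The crystal $B(\lambda)$ embeds in $B(\infty)$, preserving the $\varepsilon_i$ and shifting weights by $-\lambda$. The image is $\{b:\varepsilon_i(b^*)\le\lambda_i\text{ for all }i\}$, where $*$ is Kashiwara's weight-preserving involution [K1, §8].

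2. The crystal $B(N\omega)$ consists of the Lakshmibai–Seshadri (LS) paths $p$ on $[0,N]$ with $p(0)=0$ [L1, K2]. Their velocities increase in $W\omega$. Each bend, at a time $\tau$, can be refined to a saturated chain whose steps $\gamma\to s_\beta\gamma$ satisfy $\tau\langle\gamma,\beta^\vee\rangle\in\mathbb Z$. The weight of $p$ is $p(N)$, and $\varepsilon_i(p)=-\min_\tau p(\tau)_i$.

Take $N$ large, and prolong LS paths with velocity $\omega$. By these results, $b\mapsto\pi=\theta+b^*$ is a bijection
$$\{b\in B(\theta):\varepsilon_i(b)=0\text{ for }i\in M\}\longrightarrow\{\text{dominant LS paths from }\theta\},\tag{4.1}$$
and $\nu(\pi)=\operatorname{wt}b$.

### From strict paths to LS paths

Let $\sigma$ be a strict path with $V(\sigma)\ne0$, starting from a strictly dominant $\theta$. We define a dominant LS path $\hat\sigma$ with $\nu(\hat\sigma)=\nu(\sigma)$. Bends at integer times always satisfy the LS condition, so consider $\tau\notin\mathbb Z$.

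If $\omega$ is minuscule, then $R_\tau$ is the identity and no wall is met at time $\tau$. So $\sigma$ is an LS path, and we put $\hat\sigma=\sigma$.

Otherwise $W\omega$ consists of short roots, and $|\gamma_i|\le1$ unless $\gamma=\pm\alpha_i$. By (3.1), the only possible off-diagonal entries of $R_\tau$ are
$$R_\tau(-\beta,\beta)=h_\beta(2\tau)\,t_\beta^{-1}\prod_it_i^{k_i},\qquad\beta=\sum_ik_i\alpha_i>0.$$
Also, wall $i$ can be reached at time $\tau$ only with velocity $-\alpha_i$. Since velocities increase, $\sigma$ has at most one bend at a non-integer time. On the surrounding unit interval $[m,m+1]$, the path is an excursion
$$y\to y-\beta/2\to y$$
from an integral weight $y$. If there is no such bend, or if $\beta$ is simple, then $\sigma$ is an LS path and we put $\hat\sigma=\sigma$.

If $\beta$ is not simple, let $\alpha_i$ be the first short simple root in the support of $\beta$ with $y_i>0$. Define $\hat\sigma$ by replacing $\beta$ with $\alpha_i$ in the excursion. It is dominant because $y_i\ge1$.

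To see that its velocities still increase, let $\alpha<\beta$ be positive short roots. Some $j$ in the support of $\beta-\alpha$ has $(\beta-\alpha)_j>0$. Then $s_j\beta=\beta-\alpha_j$ or $s_j\alpha=\alpha+\alpha_j$. Induction on the height of $\beta-\alpha$ gives $\alpha\prec\beta$ and $-\beta\prec-\alpha$. So $\hat\sigma$ is an LS path.

It remains to check that $i$ exists. Strictness gives $y_i>0$ whenever $\beta_i\ge0$.

- In $E_8$, take any $i$ with $\beta_i>0$.
- In $B_r$, the short simple root pairs nonnegatively with every positive short root and lies in its support.
- In $F_4$, either $\beta$ lies in the subsystem $B_3$, or both short simple roots $\alpha_3,\alpha_4$ lie in its support. In the latter case $\beta_3$ and $\beta_4$ cannot both be negative, since that would force $\beta=-\alpha_3-\alpha_4$.
- In $G_2$, with $\alpha_1$ short, $i=1$ works unless $\beta=\alpha_1+\alpha_2$ and $y_1=0$.

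In this one exceptional case, strictness forces the velocities of $\sigma$ to be $-\omega,-\beta,\beta,\omega$, with $m=\theta_1\geq 1$. On $[m-1,m+2]$ we give $\hat\sigma$ the velocities $-\beta,-\alpha_1,\alpha_1,\beta$, for durations $1,\frac12,\frac12,1$. In the coordinates $(y_1,y_2)$, this piece passes through $(1,\theta_2)$, $(2,\theta_2-1)$, $(1,\theta_2-\frac12)$ and returns the same way. So $\hat\sigma$ is again a dominant LS path.

For a dominant LS path $\pi$, put
$$G(\pi)=\sum_{\hat\sigma=\pi}V(\sigma),$$
with $G(\pi)=0$ if $\pi$ starts on a wall. For minuscule $\omega$, this is $V(\pi)$ if $\pi$ is strict and $0$ otherwise. In the other cases there is at most one term for each positive short root, besides the exceptional $G_2$ path.

### The formula

Choose $I=I_1\supset\dots\supset I_{r+1}=\emptyset$, removing at each step a node whose fundamental weight is small for $I_j$. For $b\in B(\theta)$, let $b_j$ be the highest element of its $I_j$-component. Apply (4.1) to the element $b_{j+1}$ of that component to obtain a path $\pi_j(b)$.

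**Theorem 2.** *For every root system, all data satisfying (W1)–(W3), and every strictly dominant $\theta\in X$,*
$$\mathcal W_I(\theta)=\sum_{b\in B(\theta)}G(b)\,x^{\operatorname{wt}b},\qquad G(b)=\prod_{j=1}^rG(\pi_j(b)).$$

*Proof.* Group the terms of Theorem 1 according to $\hat\sigma$, and use (4.1). This gives
$$\mathcal W_I(\theta)=\sum_bG(\pi_1(b))\,\mathcal W_{I_2}(\operatorname{wt}b),$$
summed over the $I_2$-highest elements of $B(\theta)$. Terms for which $\operatorname{wt}b$ is singular for $I_2$ have coefficient zero. Now use induction on the rank. ∎

*Example.* Take $G_2$ with $n=1$ and $\theta=\rho$. Two strict paths with $\nu=\theta-3\omega$ have nonzero weight. They are the exceptional path $\sigma$, of weight $t^3(1-t)$, and $\hat\sigma$, of weight $t^2(1-t)^2$. Thus $G(\hat\sigma)=t^2(1-t)$, which agrees with the Casselman–Shalika formula.

## 5. Patterns and the product formula

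### Patterns

Suppose that $\omega$ is minuscule and $\Phi$ is irreducible and simply laced, or that $\omega=e_1$ in type $B_r$, $C_r$ or $D_r$. There is a poset $H$, with colours $c:H\to I$ and multiplicities $m_v\in\{1,2\}$, having the following properties.

- Weights $\gamma\in W\omega$ correspond to order ideals $H_\gamma$, with $\gamma=\omega-\sum_{v\in H_\gamma}m_v\alpha_{c(v)}$. Moreover $\gamma\preceq\delta$ if and only if $H_\gamma\supseteq H_\delta$.
- We have $\gamma_i>0$ exactly when an element $v$ of colour $i$ can be added to $H_\gamma$, and $\gamma_i<0$ exactly when one can be removed. In both cases $|\gamma_i|=m_v$.
- Elements of equal or adjacent colours are comparable.

In the simply laced case, $H=\{\beta>0:\langle\omega,\beta^\vee\rangle=1\}$ with the usual order, and $m_v=1$. The addable or removable element of colour $i$ is $\pm u_\gamma\alpha_i$ [Pr, St].

For $\omega=e_1$, the poset $H$ is a row, increasing from left to right, with colours
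$$1,\dots,r-1,\ r,\ r-1,\dots,1\quad(B_r,C_r),\qquad 1,\dots,r-2,\ \{r-1,r\},\ r-2,\dots,1\quad(D_r).$$
The two middle elements in type $D$ are incomparable. Only the middle element in type $B$ has $m_v=2$.

A **pattern** with dominant top weight $\theta$ is a map $a:H\to\mathbb Z_{\ge0}$ whose *times* $\tau_v=a_v/m_v$ weakly decrease along $H$, and which satisfies
$$a_v\le\Big\langle\theta-\sum_{v'>v}a_{v'}\alpha_{c(v')},\ \alpha_{c(v)}^\vee\Big\rangle.\tag{5.1}$$
Call $v$ **boxed** if equality holds. Attach to $a$ the path
$$\pi(\tau)=\theta+\tau\omega-\sum_vm_v\min(\tau,\tau_v)\,\alpha_{c(v)},\qquad\nu(\pi)=\theta-\sum_va_v\alpha_{c(v)}.$$

By the properties above, the right side of (5.1) minus the left side equals $\pi(\tau_v)_{c(v)}$. The coordinate $\pi_i$ decreases only while some $v$ of colour $i$ is removable, and it then decreases until time $\tau_v$. So (5.1) says exactly that $\pi$ is dominant. A bend $\gamma\to\delta$ at time $\tau$ corresponds to the **level set** $C=\{v:\tau_v=\tau\}=H_\gamma\setminus H_\delta$.

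**Lemma 5.1.** Let $\theta$ be strictly dominant. Then $\pi$ is strict if and only if, for each boxed $v$, the level set of $v$ has both a minimal and a maximal element of colour $c(v)$. In that case the set $J$ at a bend is the set of colours of its boxed elements.

*Proof.* A maximal element of $C$ of colour $i$ forces $\gamma_i<0$. Conversely, suppose $\gamma_i<0\le\delta_i$. The removable element of $H_\gamma$ of colour $i$ cannot lie in $H_\delta$, so it is a maximal element of $C$. Dually, a minimal element of colour $i$ forces $\delta_i>0$, and one exists if $\gamma_i\le0<\delta_i$.

A strict path has $\gamma_i<0<\delta_i$ whenever it meets wall $i$. A non-strict path starts to run along some wall $i$ at a bend with $\gamma_i<0=\delta_i$. The lemma follows. ∎

### The product formula

Let $\Phi$ be simply laced and $\omega$ minuscule. Take the data of Example A, and write $n$ for $n_\alpha$.

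For $v\in H$ with $a_v>0$, consider the ideal $\{v':a_{v'}>a_v\}$. Put $\epsilon_v=1$ if an element $v_0$ of colour $c(v)$ can be added to it, $\epsilon_v=-1$ if such a $v_0$ can be removed from it, and $\epsilon_v=0$ otherwise. If $\epsilon_v\ne0$, put
$$d_v=\tfrac12\big(\operatorname{ht}v-\operatorname{ht}v_0+1+\epsilon_v\big)>0.$$

**Theorem 3.** *If the path $\pi$ of a pattern with strictly dominant top weight is strict, then $V(\pi)=\prod_{a_v>0}f_v$, where*
$$f_v=\begin{cases}-t^{d_v}&n\mid a_v,\ v\text{ boxed and maximal in its level set},\\(1-t^{d_v})^{\epsilon_v}&n\mid a_v,\text{ otherwise},\\ g(a_v)&n\nmid a_v,\ v\text{ boxed and }d_v=1,\\0&n\nmid a_v,\text{ otherwise}.\end{cases}$$

In types $A$, $D$, $E_6$ and $E_7$, every step in Theorem 2 is minuscule. So each nonzero $G(b)$ is a product of such factors, indexed by positive roots.

Product formulas for these $R$-polynomials were obtained case by case by Brenti [Br], and the shape of ours was suggested by Okada's weights [O]. The uniform proof below borrows its bookkeeping from $q$-characters.

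*Proof.* For $\gamma\preceq\delta$ and $v\in H_\gamma\setminus H_\delta$, define $\epsilon_v$ and $d_v$ using the ideal $H_\delta$. Put
$$F(\gamma,\delta)=\prod_{v\in H_\gamma\setminus H_\delta}(1-t^{d_v})^{\epsilon_v},$$
and put $F(\gamma,\delta)=0$ if $\gamma\not\preceq\delta$.

*Step 1: a generating function.* Let $z$ be an indeterminate. Put $Y_j(\delta)=z^{1-k}$, $0$ or $-z^{-1-k}$ according as $\delta_j=1$, $0$ or $-1$, where $k=|\operatorname{ht}u_\delta\alpha_j|$. Let $A_{ii}=z+z^{-1}$, let $A_{ij}=-1$ for adjacent nodes, and let $A_{ij}=0$ otherwise.

If an element of colour $i$ and height $k$ is added to $H_\delta$, then
$$Y_j(s_i\delta)-Y_j(\delta)=-z^{-k}A_{ij}.\tag{5.2}$$
This is clear unless $j$ is adjacent to $i$. In that case $\delta_j$ rises by $1$, and $\operatorname{ht}u_\delta\alpha_j$ rises by $k$. By Deodhar's lemma, this height is $1$ whenever $\delta_j=0$. So $Y_j$ goes from $0$ to $z^{-k}$, or from $-z^{-k}$ to $0$. This proves (5.2).

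The value $F(\gamma,\delta)$ is determined by
$$\chi(\gamma,\delta)=\sum_v\epsilon_vz^{2d_v}=\sum_{v\in H_\gamma\setminus H_\delta}z^{1+\operatorname{ht}v}\,Y_{c(v)}(\delta).$$

*Step 2: three identities.* Suppose $\gamma\preceq\delta$, $\gamma_i=-1$ and $\delta_i=1$. Put $\gamma'=s_i\gamma$ and $\delta'=s_i\delta$. Write $H_{\delta'}=H_\delta\cup\{v_0\}$ and $H_\gamma=H_{\gamma'}\cup\{v_1\}$, and let $k_0,k_1$ be the heights of $v_0,v_1$.

Then $v_1\notin H_\delta$, so $v_0\le v_1$. Hence $\gamma'\preceq\delta$ and $\gamma\preceq\delta'$. With $d=1+(k_1-k_0)/2$, we claim that
$$F(\gamma,\delta)=(1-t^d)F(\gamma',\delta),\qquad F(\gamma',\delta')=(1-t^{d-1})F(\gamma,\delta'),\qquad F(\gamma,\delta')=F(\gamma',\delta).\tag{5.3}$$
The first two follow by isolating the factor of $v_1$. If $v_0=v_1$, both sides of the second vanish. For the third, (5.2) gives
$$z^{-1}\big(\chi(\gamma,\delta')-\chi(\gamma',\delta)\big)=-(z^{k_1}-z^{k_0})z^{-1-k_0}-z^{-k_0}\sum_{v\in H_{\gamma'}\setminus H_\delta}z^{\operatorname{ht}v}A_{i,c(v)}.$$
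Apply (5.2) along a chain from $\delta$ to $\gamma'$, and replace $z$ by $z^{-1}$. This shows that the last sum is $z^{k_0-1}-z^{k_1-1}$. So the right side is zero.

*Step 3: $R_\tau=F$ when $n\mid\tau$.* The two agree for $\gamma=\omega$. Let $\gamma_i=-1$ and $\gamma'=s_i\gamma$. By (3.1), it suffices to check that
$$F(\gamma,\delta)=\begin{cases}F(\gamma',\delta)&\delta_i=0,\\F(\gamma',s_i\delta)&\delta_i=-1,\\(1-t)F(\gamma',\delta)+tF(\gamma',s_i\delta)&\delta_i=1.\end{cases}$$
If $\delta_i=0$, then $\gamma\preceq\delta$ is equivalent to $\gamma'\preceq\delta$, and the extra element has $\epsilon_v=0$. The other two cases follow from (5.3), because $(1-t)+t(1-t^{d-1})=1-t^d$. If $\gamma$ is not below the larger of $\delta$ and $s_i\delta$, all terms vanish.

*Step 4: the walls.* At a bend, $\delta_j=1$ for all $j\in J$. Since $\omega$ is minuscule, the roots $\alpha_j$, $j\in J$, are mutually orthogonal.

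Suppose $n\mid\tau$, so that $g(\tau)-h(\tau)=-1$. By (5.3), replacing $\delta$ by $s_j\delta$ divides $F$ by $1-t^{d_j}$. Here $d_j$ is the value of $d_v$ at the maximal element of colour $j$ in the level set. The other reflections in $W_J$ do not change $d_j$. Thus
$$V_\tau(\gamma,\delta;J)=F(\gamma,\delta)\prod_{j\in J}\Big(1-\frac1{1-t^{d_j}}\Big)=F(\gamma,\delta)\prod_{j\in J}\frac{-t^{d_j}}{1-t^{d_j}}.$$

Suppose $n\nmid\tau$. Then $R_\tau$ is the identity. So $V_\tau=g(\tau)^{|J|}$ if $\delta-\gamma=\sum_{j\in J}\alpha_j$, and $V_\tau=0$ otherwise.

In both cases $V_\tau$ is the product of the $f_v$ over the level set. ∎

## 6. Classical types and the two conjectures

Take Example A or B in type $B_r$, $C_r$ or $D_r$, with $\omega=e_1$. Fix a time $\tau$. Let $t$ and $h=h(\tau)$ be the data of the roots $e_i-e_j$. Put $h'=h_r(2\tau)$ in type $B$, $h'=h_r(\tau)$ in type $C$, and $h'=0$ in type $D$.

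**Proposition 6.1.** The bends $\gamma\to\delta$ of a strict path have the following weights.

| Walls $J$ | Bend | Weight |
|---|---|---|
| empty | $\gamma\ne-\delta$ | $h$ |
| empty | $-e_j\to e_j$ | $h+t^{r-j}(h'-h)$ |
| nonempty | $\gamma=\big(\prod_{i\in J}s_i\big)\delta$ | $\prod_{i\in J}g_i(\tau\delta_i)$ |
| $\{i\}$ | $-e_j\to e_j$, with $\gamma\ne s_i\delta$ | $t^{r-j}(h'-h)$ |

*Proof.* By (3.1), the row of $R_\tau$ indexed by $e_j$ is $[e_j]+h\sum_{k<j}[e_k]$. The row indexed by $-e_r$ is $[-e_r]+h'[e_r]+h\sum_{k<r}[e_k]$.

Now apply $L_{r-1},L_{r-2},\dots$ in turn. All entries with $\gamma\prec\delta$ equal $h$, except for $\kappa_j=R_\tau(-e_j,e_j)$, which satisfies $\kappa_{j-1}=h^2+t\kappa_j$. Since $h\in\{0,1-t\}$, this says $\kappa_{j-1}-h=t(\kappa_j-h)$. The first two lines follow.

The conditions $\gamma\prec\delta$ and $\gamma_i<0<\delta_i$ for $i\in J$ leave only the listed bends on walls. We have $|J|=2$ only for $-e_{r-1}\to e_{r-1}$ in type $D$, where $\kappa_{r-1}=h^2$. The last two lines now follow from (3.2), using $(g(\tau)-h)h=-h$. ∎

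Together with Theorem 1, this gives a closed formula in every classical case of Examples A and B.

### Littelmann patterns

A **Littelmann pattern** is a sequence of rows as in §5, for the subsystems $\{k,\dots,r\}$, $k=1,2,\dots$. The first row has top weight $\theta$. The top weight of each later row is the weight $\nu$ of the preceding row. The last row has type $B_1$, $C_1$ or $D_2$, and its $\nu$ is the weight $\operatorname{wt}a$ of the pattern. These are the patterns that index $B(\theta)$ in [L2, §§6–7].

Call such a pattern **strict** if all its top weights are strictly dominant and all its paths are strict. Call a level set **symmetric** if its left and right ends are distinct elements of the same colour.

**Lemma 6.2.** A Littelmann pattern is strict if and only if the following holds.

**(S)** No boxed entry is $0$, and a boxed entry has the same time as a right neighbour only if it is the left end of a symmetric level set.

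*Proof.* Strictness implies (S) by Lemma 5.1, since each colour occurs at most twice in a row.

Assume (S). If a top weight had $\theta_j=0$, the rightmost entry of colour $j$ in that row would be boxed. It would also be $0$ or have the same time as its right neighbour. This contradicts (S). So all top weights are strictly dominant, and consequently no final ray lies in a wall.

If a path ran along wall $j$, it would therefore leave that wall at a bend with $\gamma_j=0<\delta_j$. As in the proof of Lemma 5.1, this level set has a boxed minimal element of colour $j$ and no maximal element of colour $j$. This also contradicts (S). ∎

### Types $B$ and $C$

Call an entry **circled** if it has the same time as its right neighbour, or if it is the last in its row and equals $0$.

**Theorem 4.** *In Example A, with $Q=1$ on short roots, take type $B_r$ with $n$ even or type $C_r$ with $n$ odd. For strictly dominant $\theta$,*
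$$\mathcal W_I(\theta)=\sum_ax^{\operatorname{wt}a}\prod_v\begin{cases}h_{c(v)}(a_v)&v\text{ neither boxed nor circled},\\g_{c(v)}(a_v)&v\text{ boxed only},\\1&v\text{ circled only},\\0&v\text{ both},\end{cases}$$
*summed over Littelmann patterns.*

In type $B$ this is the rule conjectured in [BBCG]. In type $C$ it is the known rule of [BeBF, FZ1].

*Proof.* Under these hypotheses $h'=h$ for every $\tau$, and both vanish for $\tau\notin\mathbb Z$. So every path of nonzero weight comes from a pattern, and the fourth line of Proposition 6.1 is zero.

By Lemma 6.2, the strict patterns with no bend of the fourth kind are exactly those with no entry both boxed and circled. In such a pattern, each level set of positive time has one uncircled entry. If that entry is boxed, it is the whole level set. So the displayed product is the product of the bend weights. Now iterate Theorem 1. ∎

### Type $D$

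We recall the weights of [CG2], where our boxed entries are called critical or circled. Join equal neighbouring entries of a row to form components. A component is a **multiple leaner** if it contains two entries of the same colour. It then contains both middle entries and has a leg on each side of them.

Put $\sigma(v)=g(a_v)$ if $v$ is boxed, and $\sigma(v)=h(a_v)$ otherwise. A component of zeros has weight $1$. Any other component $C$ has the following weight.

- If $C$ is not a multiple leaner, then $\sigma(C)=\sigma(v)$ for a rightmost entry $v$. If there are two, a fixed middle column is used.
- If $C$ is a non-symmetric multiple leaner, then $\sigma(C)=\sigma(v)$ for the end $v$ of its shorter leg.
- Let $C$ be a symmetric multiple leaner with $2l$ entries and right end $v$, and let $v'$ be a left neighbour of $v$. Then $\sigma(C)=\sigma(v)(1-t^l)$ if $v$ is unboxed, and $\sigma(C)=\sigma(v)\sigma(v')t^{l-1}$ if $v$ is boxed.

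**Theorem 5.** *In Example A in type $D_r$, for every $n$ and every strictly dominant $\theta$,*
$$\mathcal W_I(\theta)=\sum_{a\text{ satisfying (S)}}x^{\operatorname{wt}a}\prod_C\sigma(C).$$

*Proof.* By Theorem 1 and Lemma 6.2, it suffices to match the weight of each bend in a strict pattern. A level set is either a single component or consists of the two middle entries. By Lemma 5.1, a boxed entry is either a component by itself or an end of a symmetric multiple leaner. With $g=g(\tau)$ and $h'=0$, Proposition 6.1 gives the following weights.

- The two middle entries have weight $h-th=h^2$, $-th=gh$ or $g^2$, according as none, one or both are boxed.
- A symmetric multiple leaner with ends of colour $j$ has $l=r-j$. Its weight is $h(1-t^l)$ if its ends are unboxed, and $-t^lh=ght^{l-1}$ if they are boxed.
- Any other level set has weight $g$ if it is a single boxed entry, and weight $h$ otherwise.

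These agree with $\prod_C\sigma(C)$. ∎

Conjecture 1 of [CG2] is the same identity with (S) replaced by a weaker condition.

**(S′)** No boxed entry is $0$, and a boxed entry equals a right neighbour only inside a multiple leaner.

**Proposition 6.3.** For $r\le4$, conditions (S) and (S′) agree, so the conjecture holds as stated. For $r=5$, the conjecture as stated is false.

*Proof.* Suppose a pattern satisfies (S′) but is not strict. In a row of rank $k$, number the colours $1,\dots,k$. Write $a_j\ge\bar a_j$ for the two entries of colour $j\le k-2$.

*Case 1: some top weight is singular.* Take the last such row, which is not the first row, and let $\theta_j=0$. The rightmost entry of colour $j$ is boxed. By (S′), it has an equal right neighbour and lies in a multiple leaner.

If $j$ were a middle colour, this entry would also equal its left neighbour, and the next top weight would be singular. So $2\le j\le k-2$, which gives $k\ge4$ and $r\ge5$. For $k=4$, regularity of the next top weight shows that the row is $(b,c,\{c,c\},c,c)$ with $b>c>0$.

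*Case 2: all top weights are regular.* Then some path runs along a wall $j$ for a bounded interval. It leaves the wall at a boxed entry $a_j$ that equals a right neighbour, so $a_j$ lies in a multiple leaner.

The two middle entries are therefore equal, and the interval is $(\bar a_{j+1},a_{j+1})$, with $\bar a_j=\bar a_{j+1}<a_{j+1}=a_j$. The leaner contains $\bar a_{k-2}$, so $j+1<k-2$ and $k\ge5$. For $k=5$, the row is $(b,b,b,\{b,b\},b,\theta_1,\theta_1)$ with $b>\theta_1$.

Both cases need $r\ge5$, which proves the first claim.

Now take $r=5$, $n=1$ and $(\theta_1,\dots,\theta_5)=(1,1,2,1,1)$. Consider the weight
$$\theta-(3\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4+2\alpha_5).$$
In Case 1, the second row would use at least $3\alpha_2$. Only the leftmost entry of the first row could then be nonzero, and the second top weight would not be singular at node $3$. So Case 1 does not occur at this weight.

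Case 2 gives exactly one pattern. Its first row is
$$(\boxed2,\ 2,\ 2,\ \{2,2\},\ 2,\ 1,\ \boxed1),$$
and its other rows are zero. It satisfies (5.1) and (S′), and its weight is $-t(1-t)\ne0$. By Theorem 5, the conjectured coefficient differs from the true one by exactly this amount. ∎
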